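\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper, top=2cm, bottom=2.5cm, left=2.5cm, right=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\ka}{\kappa}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
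\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\vskip -1cm Stochastic 2D Navier-Stokes Equations with Space-Time White Noise on the Whole Plane: Well-Posedness and Invariant Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the incompressible Navier-Stokes equations on $\R^2$ forced by space-time white noise, with or without linear friction. On the torus, global well-posedness for almost every initial datum with respect to the Gaussian enstrophy measure goes back to Da Prato and Debussche. We prove the corresponding result in infinite volume, where the velocity is a distribution that is unbounded at infinity. The solution is probabilistically strong and pathwise unique, and it is the limit of the periodic approximations. Without friction, this limit requires a divergent random Galilean transformation. The proof rests on a stability estimate obtained by applying the Sobolevski\u{\i}-Kato-Fujita method in frames that move with the fluid. As an application, the Gaussian measure is invariant and mixing: in the fixed frame and at an exponential rate if there is friction, and in the frame of a tracer particle otherwise.
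\end{abstract}

\section{Introduction}

A viscous incompressible fluid that fills the plane, and is stirred by a random force uncorrelated in space and time, is described by
\begin{equation}\label{EQ:NS0}
\begin{cases}
\partial_tu-\Delta u+\g u+(u\cdot\nabla)u+\nabla p=\sqrt2\,\xi\\
\div u=0
\end{cases}
\qquad\text{in }(0,+\infty)\times\R^2 .
\end{equation}
Here $u$ is the velocity, $p$ is the pressure and $\xi$ is a vector-valued space-time white noise. The constant $\g\ge0$ is a friction coefficient, and $\g=0$ gives the usual N-S equations. Any other positive values of the viscosity and of the noise strength are reduced to these by a change of units. The non-linearity formally conserves both energy and enstrophy, so one expects the Gaussian measure
\[
\mu(\mathrm{d}u)\ \propto\ \exp\Big(-\frac12\int_{\R^2}\big(|\curl u|^2+\g|u|^2\big)\d x\Big)\d u
\]
to be invariant. For $\g=0$ this is the enstrophy measure, under which the vorticity is a white noise.

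On the torus this picture is a theorem. Stationary weak solutions were constructed in \cite{AC90}, and global strong solutions for $\mu$-almost every initial datum in \cite{DD02}. Pathwise uniqueness among solutions with marginals $\mu$ is proved in \cite{AF04}, and the strong Feller property in \cite{ZZ17}. Noises for which the invariant measure is no longer explicit are treated in \cite{HR24,HZ25}. All these works use norms that are finite only in finite volume.

Other singular equations have been solved in infinite volume, for instance the dynamic $\Phi^4_2$ model \cite{MW17} and the KPZ equation \cite{PR19}. They have a local non-linearity, together with a strong damping or a maximum principle. Equation \eqref{EQ:NS0} has none of these features. For the N-S equations on $\R^2$, results with rough noise such as \cite{BF19} concern solutions that are integrable at infinity. The global theory of non-decaying deterministic flows relies on bounded vorticity (\textit{cf.} \cite{GMS01,Zel13}, and \cite{CK24} for Euler flows with unbounded velocity). The closest result known to us is \cite{GT20}. It gives existence and uniqueness in law on $\R^2$ for a hyperviscous equation whose invariant measure is a white noise for the velocity. To our knowledge, neither strong solutions nor pathwise uniqueness have been obtained for \eqref{EQ:NS0}, for any $\g$.

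Two obstacles appear on the plane. First, the solution is unbounded, so perturbations may be amplified arbitrarily fast far from the origin. The pressure transmits them back with only polynomial attenuation. Second, for $\g=0$ there is an infrared divergence. On a torus of size $L$ the local mean velocity has variance of order $\log L$, and in the limit the small eddies are swept past a fixed observer at infinite speed (\textit{cf.} \cite{Kra64}).

In Section \ref{SEC:main} we prove that, for every $\g\ge0$ and $\mu$-almost every initial datum, equation \eqref{EQ:NS0} has a global and pathwise unique strong solution (see Theorem \ref{TH:main}). It is the limit in law of the stationary periodic approximations. If $\g=0$, these must first be written in the inertial frame in which the fluid near the origin is initially at rest.

The starting point is the idea of Ferrari \cite[Section 3.2]{Fer24}, who adapted the method of \cite{Sob59,FK64} to improve the path regularity of the stochastic N-S equations in a bounded domain. There, an \textit{a priori} bound which is only $L^p$ in time is inserted into the mild formulation. H\"older's inequality removes the singular kernel, and Gr\"onwall's lemma is applied to the $p$-th power of the norm. We apply this argument to the difference of two solutions, with the $L^p$ bound supplied by the Gaussian measure. The new point is to do so at the length scale $(\log R)^{-1/2}$, and along the trajectories of the velocity mollified at that scale. This gives an amplification rate of order $\log R$ in the ball of radius $R$, whereas the square of the mollified velocity can be of order $(\log R)^2$ there. For short times the resulting loss is a small power of $R$, and the decay of the pressure kernel compensates for it.

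The balance between a logarithmic rate and a polynomially small error goes back to Yudovich \cite{Yud63}. It was used for Gibbs measures of Schr\"odinger equations on the line by Bourgain \cite{Bou00} and by Bringmann and Staffilani \cite{BS25}. Removing the local mean of a drift by a moving frame is a device familiar from \cite{CV10}.

In Section \ref{SEC:measure} we prove that $\mu$ is invariant and mixing (see Theorem \ref{TH:ergo}). For $\g=0$ this statement concerns the fluid as seen from a tracer particle, that is, the quasi-Lagrangian velocity of \cite{BL87}. Its stationarity is an instance of a classical principle for incompressible random flows (\textit{cf.} \cite{PS76}). We also show that the change of frame cannot be avoided (see Proposition \ref{PROP:sweep}).

\begin{remark}
Our uniqueness theorem is deterministic and does not refer to $\mu$. Existence, as in \cite{DD02}, is proved for $\mu$-almost every datum. We do not construct a solution from a prescribed datum such as $u_0=0$.

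An abstract criterion for uniqueness in law of energy solutions is given in \cite{GPP24}, and it may well apply to \eqref{EQ:NS0} when $\g>0$. That approach does not provide strong solutions or pathwise uniqueness.
\end{remark}

\section{Preliminaries}

\subsection{Functional setting}
Throughout the paper
\[
\ka:=1/10,\qquad \jp{x}:=1+|x|,\qquad \tau_yf:=f(y+\cdot).
\]
We write $\cS$ for the Schwartz space on $\R^2$ and $\jp{f,\varphi}$ for its pairing with $\cS'$. The same notation is used for scalar, vector and matrix fields. Constants $C$ may change from line to line and may depend on $\g$.

We fix a radial $\rho\in\cS$ with $0\le\hat\rho\le1$, $\hat\rho(k)=1$ for $|k|\le1$ and $\hat\rho(k)=0$ for $|k|\ge2$. For $j\in\Z$ let
\[
\rho_j:=4^j\rho(2^j\cdot),\qquad S_jf:=\rho_j*f,\qquad \Delta_j:=S_j-S_{j-1}.
\]
We set $D_0:=S_0$ and $D_j:=\Delta_j$ for $j\ge1$. For $\alpha\in\R$ and $\theta\ge0$, the weighted Besov space $\cC^\alpha_\theta$ is defined by the norm
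\[
\|f\|_{\alpha,\theta}:=\sup_{j\ge0}2^{\alpha j}\|D_jf\|_\theta,\qquad\text{where}\quad \|f\|_\theta:=\sup_{x\in\R^2}\jp{x}^{-\theta}|f(x)| .
\]
Since $\jp{x+y}\le\jp x\jp y$, we have
\begin{equation}\label{EQ:weights}
\|\tau_yf\|_{\alpha,\theta}\le\jp y^\theta\|f\|_{\alpha,\theta},\qquad \|h*f\|_\theta\le\|\jp\cdot^\theta h\|_{L^1}\|f\|_\theta .
\end{equation}
In particular
\begin{equation}\label{EQ:low}
\|\nabla S_{-j}f\|_\theta\le C2^{-j(1-\theta)}\|f\|_{\alpha,\theta}\qquad\forall\,j\ge1 .
\end{equation}
The following facts are standard (\textit{cf.} \cite[Section 2]{GH19} and \cite[Chapter 6]{Tri06}).

\begin{lemma}\label{LEM:besov}
Let $\theta,\theta'\ge0$.
\begin{enumerate}[label=(\alph*)]
\item If $0<\alpha<\beta$, then $\|fg\|_{-\alpha,\theta+\theta'}\le C\|f\|_{-\alpha,\theta}\|g\|_{\beta,\theta'}$.
\item For $\alpha\in\R$, $\delta\ge0$, $j\ge0$ and $0<t\le T$,
\[
\|(1-S_j)f\|_{\alpha-\delta,\theta}\le C2^{-\delta j}\|f\|_{\alpha,\theta},\qquad \|e^{t\Delta}f\|_{\alpha+\delta,\theta}\le C_Tt^{-\delta/2}\|f\|_{\alpha,\theta}.
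\]
\item If $\alpha>\alpha'$ and $\theta<\theta'$, the embedding $\cC^\alpha_\theta\subset\cC^{\alpha'}_{\theta'}$ is compact, and its range lies in the closure of $\cS$.
\end{enumerate}
\end{lemma}

Our phase space $E$ is the closure of the Schwartz vector fields in $\cC^{-3}_{2\ka}$. It is a separable Banach space that contains the constants, and $(y,f)\mapsto\tau_yf$ is continuous from $\R^2\times E$ to $E$.

We will also use a form of Bernstein's inequality. Let $j\ge0$ and let $f\in\cS'$ have spectrum in $\{|k|\le2^{j+1}\}$, so that $f=\rho_{j+1}*f$. If $\Psi\ge0$ is convex and increasing, Jensen's inequality gives, for every $N\geq 0$,
\begin{equation}\label{EQ:jensen}
\Psi\big(|f(x)|/\|\rho\|_{L^1}\big)\le C_N4^j\jp x^N\int_{\R^2}\jp y^{-N}\Psi(|f(y)|)\d y .
\end{equation}
The choice $\Psi(r)=r^p$, $N=\theta p$ yields
\begin{equation}\label{EQ:bernstein}
\|f\|_\theta^p\le C4^j\int_{\R^2}\jp y^{-\theta p}|f(y)|^p\d y .
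\end{equation}

\subsection{Operators}
Let $\Pi$ be the Leray projector, with symbol $\Pi(k)=I-k\otimes k/|k|^2$. The operator $\Delta_j\Pi\div$ is the convolution with $8^jh(2^j\cdot)$ for a fixed $h\in\cS$. By \eqref{EQ:weights},
\[
\|\Delta_j\Pi\div F\|_\theta\le C2^{j(1-\theta)}\|S_1F\|_\theta\quad(j\le0),\qquad \|\Delta_j\Pi\div F\|_\theta\le C2^{j}\|\Delta_jF\|_\theta\quad(j\ge1).
\]
Hence for $\theta<1$ and a matrix field $F\in\cC^\alpha_\theta$ we can define
\begin{equation}\label{EQ:P}
\cP F:=\sum_{j\in\Z}\Delta_j\Pi\div F,\qquad\text{and}\qquad\|\cP F\|_{\alpha-1,\theta}\le C\|F\|_{\alpha,\theta}.
\end{equation}
This is the usual normalization of the pressure for non-decaying flows, which excludes the spurious solutions $u=c(t)$. On periodic fields $\cP$ is the periodic operator $\Pi\div$. It vanishes on constant matrices and on fields of the form $fI$. Since $(1+3\ka)/2=13/20$, Lemma \ref{LEM:besov} gives
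\begin{equation}\label{EQ:smoothing}
\|e^{t\Delta}\cP F\|_{2\ka,\theta}\le C_T\,t^{-13/20}\|F\|_{-\ka,\theta}\qquad\forall\,t\in(0,T],\ \theta\in[0,1),
\end{equation}
where the constant also depends on $\theta$. Note that $t^{-13/20}\in L^{4/3}(0,T)$.

The trace of $u\otimes u$ only contributes to the pressure, so we work with the trace-free product
\[
q(u,v):=\tfrac12\big(u\otimes v+v\otimes u-(u\cdot v)I\big),\qquad q(u):=q(u,u).
\]
If $c\in\R^2$ and $w\in\cC^\alpha_\theta$ is divergence-free, with $\theta<1$, then \eqref{EQ:low} implies
\begin{equation}\label{EQ:transport}
2\cP q(c,w)=\sum_{j\in\Z}\Delta_j(c\cdot\nabla w)=c\cdot\nabla w .
\end{equation}

For $u\in E$ and $i\ge1$ we introduce the quantities
\begin{gather*}
[u]:=\sup_{j\in\Z}\sup_{x\in\R^2}\frac{|\Delta_ju(x)|}{\sqrt{1+|j|+\log\jp x}},\qquad
\tn u:=\|u\|_{-\ka,\ka}+[u]+\sup_{i\ge1}\|q(S_iu)\|_{-\ka,\ka}^{1/2},\\
d_i(u):=\|q(S_{i+1}u)-q(S_iu)\|_{-\ka,\ka}.
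\end{gather*}
They take values in $[0,+\infty]$ and are lower semicontinuous on $E$. Let $\cX$ be the Borel set of divergence-free $u\in E$ such that $\tn u<\infty$ and $q(S_iu)$ converges in $\cS'$. For $u\in\cX$ we denote the limit by $Q(u)$, so that $\|Q(u)\|_{-\ka,\ka}\le\tn u^2$. The N-S non-linearity is
\[
B(u):=\cP Q(u).
\]
Expanding $q(S_iu+c)$, we see that $\cX$ is invariant under $u\mapsto\tau_yu+c$ for $y,c\in\R^2$, and that
\begin{equation}\label{EQ:galileo}
\begin{gathered}
B(\tau_yu+c)=\tau_y\big(B(u)+c\cdot\nabla u\big),\\
\tn{\tau_yu+c}\le C\jp y\big(\tn u+|c|\big),\qquad d_i(\tau_yu+c)\le\jp y\big(d_i(u)+C2^{-\ka i/2}|c|\,[u]\big).
\end{gathered}
\end{equation}

\subsection{Brownian noise}
The projected noise $\Pi\xi$ is the time derivative of a centered Gaussian process $W$ with
\[
\mE\jp{W_t,\varphi}\jp{W_s,\psi}=(t\wedge s)\int_{\R^2}\Pi\varphi\cdot\psi\d x .
\]
The variable $D_j(W_t-W_s)(x)$ has variance at most $C4^j|t-s|$. Applying \eqref{EQ:bernstein} with large $p$, we find
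\begin{equation}\label{EQ:W}
\mE\|W_t-W_s\|^p_{-3/2,\ka}\le C_p|t-s|^{p/2}\qquad\forall\,p\in[1,\infty).
\end{equation}
We always take a version of $W$ with continuous paths in $E$.

\subsection{Abstract equation}
Equation \eqref{EQ:NS0} now reads
\begin{equation}\label{EQ:NS}
\begin{cases}
\mathrm du+[(\g-\Delta)u+B(u)]\d t=\sqrt2\d W_t\qquad t>0\\
u(0)=u_0
\end{cases}.
\end{equation}
The noise is additive, so solutions can be defined path by path.

\begin{definition}\label{DEF:sol}
Let $u_0\in E$ and $g\in C([0,T];E)$ with $g(0)=0$. A solution on $[0,T]$ with data $(u_0,g)$ is a function $u\in C([0,T];E)$ such that $u(t)\in\cX$ for almost every $t$,
\[
\int_0^T\tn{u(t)}^8\d t<\infty,
\]
and, for all $t\in[0,T]$ and $\varphi\in\cS$,
\begin{equation}\label{EQ:weak}
\jp{u(t),\varphi}+\int_0^t\big\langle(\g-\Delta)u(s)+B(u(s)),\varphi\big\rangle\d s=\jp{u_0+\sqrt2g(t),\varphi}.
\end{equation}
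A global solution is a solution on $[0,T]$ for every $T>0$.
\end{definition}

\subsection{Gaussian measures}\label{SEC:gauss}
If $\g=0$, the formal density of $\mu$ determines the velocity only up to an additive constant. We fix this constant through the continuous linear map $\la:E\to\R^2$ given by
\[
\la(u):=S_0u(0)\quad\text{if }\g=0,\qquad\qquad\la(u):=0\quad\text{if }\g>0 .
\]
We have $\jp{u-\la(u),\varphi}=\jp{u,\varphi^\circ}$, where $\varphi^\circ:=\varphi-\rho\int\varphi$ if $\g=0$ and $\varphi^\circ:=\varphi$ if $\g>0$. Let $\mu$ be the centered Gaussian measure with
\begin{equation}\label{EQ:mu}
\int\jp{u,\varphi}^2\mu(\mathrm du)=\frac1{(2\pi)^2}\int_{\R^2}\frac{|\Pi(k)\widehat{\varphi^\circ}(k)|^2}{\g+|k|^2}\d k\qquad\forall\,\varphi\in\cS .
\end{equation}
For $\g=0$, this is the law of the velocity field whose vorticity is a white noise on $\R^2$ and which satisfies $S_0u(0)=0$.

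To approximate $\mu$ we fix any sequence $L_n\to\infty$ with $0\le\log L_n\le2^n$, $n\geq1$. Let $H_n$ be the space of real divergence-free trigonometric polynomials with frequencies in
\[
\Lambda_n:=\{k\in L_n^{-1}\Z^2:0<|k|\le2^{n+1}\}.
\]
We endow it with the inner product of $L^2([0,2\pi L_n]^2)$ and regard its elements as periodic fields on $\R^2$. Let $\nu_n$ be the centered Gaussian measure on $H_n$ with covariance $(\g-\Delta)^{-1}$, and let $\mu_n$ be its image under $u\mapsto u-\la(u)$. The next lemma is proved in the appendix.

\begin{lemma}\label{LEM:gauss}
For every $p\in[1,\infty)$ there is $C>0$ such that
\begin{equation}\label{EQ:gauss}
\int\tn U^p\mu_n(\mathrm dU)\le C,\qquad\int d_i(U)^p\mu_n(\mathrm dU)\le C2^{-\ka ip/2}\qquad\forall\,n,i\ge1 .
\end{equation}
The measures $\mu_n$ converge weakly on $E$ to $\mu$, which satisfies the same bounds and $\mu(\cX)=1$. If $\g=0$, the covariance of $\la(u)$ under $\nu_n$ is $s_n^2I$, where $s_n\to\infty$ and $s_n^2\le C2^n$.
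\end{lemma}

\section{Main result}\label{SEC:main}

\begin{theorem}\label{TH:main}
Let $\g\ge0$.
\begin{enumerate}[label=$(\roman*)$]
\item\label{IT:unique} For any data $(u_0,g)$ there is at most one solution on $[0,T]$. More precisely, let $u,\bar u$ be solutions with data $(u_0,g)$, $(\bar u_0,g)$ such that $\|u_0-\bar u_0\|_{2\ka,\ka}\le1$. Then
\[
\sup_{t\in[0,T]}\|u(t)-\bar u(t)\|_{2\ka,2\ka}\le C\|u_0-\bar u_0\|_{2\ka,2\ka}^{\eta},
\]
where $C,\eta>0$ depend only on $T$ and on an upper bound for $\int_0^T(\tn u^8+\tn{\bar u}^8)\d t$.
\item\label{IT:exist} For $\mu$-almost every $u_0$, almost surely there is a global solution $u$ with data $(u_0,W)$. For every $T$, its restriction to $[0,T]$ is a Borel function of $(u_0,W|_{[0,T]})$.
\item\label{IT:limit} Let $u_0$ have law $\mu$ and be independent of $W$. Then $\sup_{t\le T}\mE\tn{u(t)}^p<\infty$ for all finite $p,T$. Moreover, the periodic approximations $(v^n,W^n)$ defined in \eqref{EQ:vn} below converge in law to $(u,W)$ in $C([0,\infty);E)^2$.
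\end{enumerate}
\end{theorem}

The proof is divided into three parts.
\begin{enumerate}
\item We study stationary Galerkin approximations on large tori. They remain stationary when seen from a tracer particle, and this gives \textit{a priori} bounds which do not depend on the period (see Lemma \ref{LEM:apriori}).
\item We estimate the difference of two solutions through a mild formulation in a moving frame (see Lemma \ref{LEM:key}). This proves \ref{IT:unique}.
\item We pass to the limit by compactness, and use uniqueness to show that the limit is a function of the data. This proves \ref{IT:exist} and \ref{IT:limit}.
\end{enumerate}

\subsection{Finite dimensional approximations}\label{SEC:galerkin}
Let $B_n(u):=S_n\cP q(S_nu)$. By \eqref{EQ:transport}, for periodic divergence-free $u$ we have
\begin{equation}\label{EQ:Bn}
B_n(u+c)=B_n(u)+c\cdot\nabla S_n^2u\qquad\forall\,c\in\R^2 .
\end{equation}
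We call a polynomial vector field $Z:H_n\to H_n$ \emph{conservative} if its divergence on $H_n$ vanishes and $Z(u)$ is orthogonal to both $u$ and $\Delta u$. Let $\beta$ be a standard Brownian motion in $H_n$. For conservative $Z$, the equation
\begin{equation}\label{EQ:SDE}
\mathrm du=[(\Delta-\g)u+Z(u)]\d t+\sqrt2\d\beta
\end{equation}
has unique global solutions, because $|u|_{H_n}^2$ is a Lyapunov function. It leaves $\nu_n$ invariant, because both the Ornstein-Uhlenbeck part and the flow of $Z$ do. The field $-B_n$ is conservative: this is the classical Liouville property and the conservation of energy and enstrophy for the truncated 2D Euler equations (\textit{cf.} \cite{AC90}).

Let $u^n$ be the stationary solution of \eqref{EQ:SDE} with $Z=-B_n$ and marginal $\nu_n$. We define
\begin{equation}\label{EQ:vn}
V^n:=\la(u^n(0)),\qquad v^n(t):=\tau_{tV^n}u^n(t)-V^n,\qquad W^n_t:=\int_0^t\tau_{sV^n}\d\beta_s .
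\end{equation}
If $\g>0$, then simply $v^n=u^n$. If $\g=0$, then $v^n$ is a Galilean transform of $u^n$ with a velocity of order $s_n\to\infty$. Translations are orthogonal maps of $H_n$, so $W^n$ is a standard Brownian motion in $H_n$, independent of $u^n(0)$. It satisfies \eqref{EQ:W} uniformly in $n$, with the same proof. By \eqref{EQ:Bn} and $\g V^n=0$,
\begin{equation}\label{EQ:vneq}
\mathrm dv^n=[(\Delta-\g)v^n-B_n(v^n)+r^n]\d t+\sqrt2\d W^n,\qquad r^n:=V^n\cdot\nabla(1-S_n^2)v^n .
\end{equation}

We now introduce the tracer particle. For $u\in C([0,\infty);E)$, the field $(t,y)\mapsto\la(\tau_yu(t))$ is continuous, locally Lipschitz in $y$, and of sublinear growth. Hence
\begin{equation}\label{EQ:Gamma}
\dot Y(t)=\la(\tau_{Y(t)}u(t)),\quad Y(0)=0,\qquad\qquad\Gamma(u)(t):=\tau_{Y(t)}u(t)-\dot Y(t)
\end{equation}
defines a map $\Gamma$ from $C([0,\infty);E)$ into itself. It is continuous, by the continuous dependence of ODEs on their coefficients. If $\g>0$, then $Y=0$ and $\Gamma$ is the identity.

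\begin{lemma}\label{LEM:tracer}
We have $\Gamma(v^n)=\check u^n-\la(\check u^n)$, where $\check u^n$ is a stationary solution, with marginal $\nu_n$, of an equation of the form \eqref{EQ:SDE} with conservative drift. In particular $U^n:=\Gamma(v^n)$ is stationary with marginal $\mu_n$.
\end{lemma}

\begin{proof}
Only the case $\g=0$ needs a proof. Let $Y^n$ be the tracer of $v^n$, and set $X^n(t):=Y^n(t)+tV^n$ and $\check u^n:=\tau_{X^n}u^n$. Then
\begin{equation}\label{EQ:Ydot}
\dot Y^n=\la(\check u^n)-V^n,\qquad\dot X^n=\la(\check u^n),\qquad\Gamma(v^n)=\check u^n-\la(\check u^n).
\end{equation}
By It\^o's formula, $\check u^n$ solves \eqref{EQ:SDE} with the Brownian motion $\check\beta:=\int_0^\cdot\tau_{X^n}\d\beta$ and with
\[
Z(u)=-B_n(u)+\la(u)\cdot\nabla u .
\]
The last term is orthogonal to $u$ and to $\Delta u$. Its derivative at $u$ is $h\mapsto\la(u)\cdot\nabla h+\la(h)\cdot\nabla u$. The first summand is antisymmetric, and the second has trace $\sum_l\la_l(\partial_lu)=S_0\div u(0)=0$. Thus $Z$ is conservative. Finally, $\check u^n(0)=u^n(0)$ has law $\nu_n$.
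\end{proof}

\begin{lemma}\label{LEM:apriori}
For all $T>0$ and $p\in[2,\infty)$ there is $C>0$ such that, for all $n,i\ge1$ and $t\le T$,
\begin{equation}\label{EQ:apriori}
\mE\tn{v^n(t)}^p\le C,\qquad\mE\,d_i(v^n(t))^p\le C2^{-\ka ip/2},\qquad\mE\|r^n(t)\|_{-2-\ka,\ka}^p\le C2^{-np/2}.
\end{equation}
Moreover, the laws of $(v^n,W^n)$ are tight in $C([0,\infty);E)^2$.
\end{lemma}

\begin{proof}
\textit{Step $1$.} We bound the tracer when $\g=0$. By \eqref{EQ:Bn},
\[
Z(\check u^n)=-B_n(U^n)+\la(\check u^n)\cdot\nabla(1-S_n^2)U^n .
\]
The map $\la$ annihilates the last term, because $S_0(1-S_n^2)=0$. So the divergent velocity drops out of \eqref{EQ:Ydot}, and
\[
\dot Y^n(t)=\int_0^t\la\big(\Delta U^n-B_n(U^n)\big)\d s+\sqrt2\,\la(\check\beta_t).
\]
The integrand is at most $C(1+\tn{U^n}^2)$, and $\la(\check\beta)$ is a Brownian motion in $\R^2$ whose covariance is bounded in $n$. By Lemmas \ref{LEM:gauss} and \ref{LEM:tracer}, all moments of $\sup_{t\le T}(|Y^n|+|\dot Y^n|)$ are bounded in $n$.

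\textit{Step $2$.} For every $\g\ge0$ we have $v^n=\tau_{-Y^n}U^n+\dot Y^n$. The first two bounds in \eqref{EQ:apriori} therefore follow from \eqref{EQ:galileo}, \eqref{EQ:gauss} and H\"older's inequality. The third follows from $\|r^n\|_{-2-\ka,\ka}\le C2^{-n}|V^n|\,\tn{v^n}$ and $s_n^2\le C2^n$.

Since $\|B_n(v^n)\|_{-1-\ka,\ka}\le C\tn{v^n}^2$, equations \eqref{EQ:vneq} and \eqref{EQ:W} give
\[
\mE\|v^n(t)-v^n(s)\|_{-2-\ka,\ka}^p\le C|t-s|^{p/2}\qquad\forall\,s,t\le T,
\]
and the same bound holds for $W^n$. Tightness follows from Kolmogorov's criterion and the compact embedding $\cC^{-2-\ka}_\ka\subset E$.
\end{proof}

\subsection{Mild formulation}
This subsection is deterministic. Let $u,\bar u$ be two solutions as in Theorem \ref{TH:main} \ref{IT:unique}, and set
\[
w:=u-\bar u,\qquad a:=\tfrac12(u+\bar u),\qquad m(t):=1+\tn{u(t)}+\tn{\bar u(t)} .
\]
Then $m\in L^8(0,T)$. We first show that $w$ is a function and that it solves a linear equation.

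\begin{lemma}\label{LEM:diff}
There is $K\ge1$, depending only on $T$ and on an upper bound for $\|m\|_{L^8}$, such that $\|w(t)\|_{2\ka,\ka}\le K$ for all $t\le T$. Moreover, in the weak sense of \eqref{EQ:weak},
\begin{equation}\label{EQ:linear}
\partial_tw=(\Delta-\g)w-2\cP q(a,w).
\end{equation}
\end{lemma}

\begin{proof}
The forcing cancels in the equation for $w$. Testing this equation with $e^{(t-s)(\Delta-\g)}\varphi$, we obtain
\[
w(t)=e^{t(\Delta-\g)}w(0)-\int_0^te^{(t-s)(\Delta-\g)}\cP\big[Q(u(s))-Q(\bar u(s))\big]\d s .
\]
By \eqref{EQ:smoothing} and H\"older's inequality,
\[
\|w(t)\|_{2\ka,\ka}\le C_T+C_T\int_0^t(t-s)^{-13/20}m(s)^2\d s\le C_T\big(1+\|m\|_{L^8}^2\big).
\]
For almost every time we have $S_iw\to w$ in $\cC_\ka^{7\ka/4}$ and $S_ia\to a$ in $\cC_\ka^{-3\ka/2}$. By Lemma \ref{LEM:besov}(a) we can pass to the limit in $q(S_iu)-q(S_i\bar u)=2q(S_ia,S_iw)$. This gives $Q(u)-Q(\bar u)=2q(a,w)$.
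\end{proof}

For an integer $J\ge0$ we write $f^J:=f(2^{-J}\cdot)$, so that $S_jf^J=(S_{j+J}f)^J$. For $\theta\in[0,1)$ it follows that
\begin{equation}\label{EQ:scaling}
\|f^J\|_{2\ka,\theta}\le C\|f\|_{2\ka,\theta},\qquad\|f\|_{2\ka,\theta}\le C2^{(2\ka+\theta)J}\|f^J\|_{2\ka,\theta},
\end{equation}
with $C$ independent of $J$. The next lemma shows that, in the units of the scale $2^{-J}$, the velocity minus its local mean is of order one up to the distance $\exp(4^J)$.

\begin{lemma}\label{LEM:coeff}
Let $f$ be a vector field with $\|f\|_{-\ka,\ka}+[f]\le M$. Set $A:=2^{-J}f^J$, $b:=S_0A$ and $R:=\exp(4^J)$. Then, with a universal constant $C$,
\[
|b(x)|\le CM\jp x,\qquad\|\tau_xA-b(x)\|_{-\ka,3\ka}\le CM\big(1+R^{-\ka}\jp x^\ka\big)\qquad\forall\,x\in\R^2 .
\]
\end{lemma}

\begin{proof}
Let $h(x):=1+R^{-\ka}\jp x^\ka$, and note that $h(x+y)\le h(x)\jp y^\ka$. We have $J\le4^J$ and $\log\jp x\le4^J+\log^+(\jp x/R)$. Thus, for all $j\in\Z$,
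\begin{equation}\label{EQ:blocks}
|\Delta_jA(x)|\le M2^{-J}\sqrt{1+|j|+J+\log\jp x}\le M\sqrt{3+|j|+\log^+(\jp x/R)}\le CM2^{\ka|j|}h(x).
\end{equation}
This gives the required bound for the blocks $D_j(\tau_xA-b(x))=\tau_x\Delta_jA$ with $j\ge1$.

The block $D_0$ is the function $y\mapsto b(x+y)-b(x)$. For $j\le0$, the identity $\nabla\Delta_jA=\nabla\rho_{j+1}*\Delta_jA$ and \eqref{EQ:blocks} imply $|\nabla\Delta_jA(x)|\le CM2^j2^{2\ka|j|}h(x)$. By \eqref{EQ:low}, the increments of $S_{-j}A$ tend to zero as $j\to\infty$. Therefore
\begin{align*}
|b(x+y)-b(x)|&\le\sum_{j\le0}|\Delta_jA(x+y)-\Delta_jA(x)|\\
&\le CMh(x)\jp y^\ka\sum_{j\le0}2^{2\ka|j|}\min(1,2^j|y|)\le CMh(x)\jp y^{3\ka}.
\end{align*}
This proves the second assertion. The first follows by taking $x=0$ in the last estimate, since $|b(0)|=2^{-J}|S_Jf(0)|\le C2^{(\ka-1)J}M$.
\end{proof}

We can now prove the central estimate. Its exponent is linear in $4^J=\log R$, and the coefficient is small on short time intervals.

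\begin{lemma}\label{LEM:key}
There are universal constants $C,c_*>0$ such that, for all integers $J\ge0$ and all $0\le t_1\le t_2\le T$,
\begin{equation}\label{EQ:key}
\|w(t_2)\|_{2\ka,2\ka}\le C2^J\exp\Big(c_*4^J\int_{t_1}^{t_2}m^4\d s\Big)\Big(\|w(t_1)\|_{2\ka,2\ka}+Ke^{-\ka4^J}\Big).
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step $1$.} We rescale. Let $R:=\exp(4^J)$, $\tilde\g:=4^{-J}\g$ and, for $t\in[0,4^JT]$,
\[
\tilde w(t):=w(4^{-J}t)^J,\qquad A(t):=2^{-J}a(4^{-J}t)^J,\qquad b(t):=S_0A(t),\qquad M(t):=m(4^{-J}t).
\]
Equation \eqref{EQ:linear} becomes $\partial_t\tilde w=(\Delta-\tilde\g)\tilde w-2\cP q(A,\tilde w)$, and $\|\tilde w(t)\|_{2\ka,\ka}\le CK$ by \eqref{EQ:scaling}. We will estimate the bounded measurable function
\[
\delta(t):=\|\tilde w(t)\|_{2\ka,2\ka}+KR^{-\ka}.
\]

\textit{Step $2$.} We write the mild formulation along a trajectory. Fix times $t_0\le t\le t_0+1$ in $[0,4^JT]$ and a point $x\in\R^2$. Let $X$ solve
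\[
\dot X(s)=b(s,X(s))\quad\text{for }s\in[t_0,t],\qquad X(t)=x .
\]
The field $b$ is continuous and locally Lipschitz in space. By Lemma \ref{LEM:coeff}, $X$ exists on all of $[t_0,t]$ and, for a universal $c_0$,
\begin{equation}\label{EQ:X}
\jp{X(s)}^{2\ka}\le\jp x^{2\ka}\exp\Big(c_0\int_s^tM\d r\Big).
\end{equation}
Let $z(s):=\tau_{X(s)}\tilde w(s)$. The change of frame adds the term $\dot X\cdot\nabla z$ to the equation, and this term equals $2\cP q(\dot X,z)$ by \eqref{EQ:transport}. Hence, testing the equation for $\tilde w$ with $\tau_{-X(s)}e^{(t-s)(\Delta-\tilde\g)}\varphi$, we get
\begin{equation}\label{EQ:mild}
z(t)=e^{(t-t_0)(\Delta-\tilde\g)}z(t_0)-2\int_{t_0}^te^{(t-s)(\Delta-\tilde\g)}\cP q\big(\tau_{X(s)}A(s)-b(s,X(s)),\,z(s)\big)\d s .
\end{equation}
By \eqref{EQ:weights} we have the two bounds
\[
\|z(s)\|_{2\ka,2\ka}\le\jp{X(s)}^{2\ka}\|\tilde w(s)\|_{2\ka,2\ka},\qquad\|z(s)\|_{2\ka,2\ka}\le\|z(s)\|_{2\ka,\ka}\le CK\jp{X(s)}^\ka .
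\]
We combine them with Lemmas \ref{LEM:besov}(a) and \ref{LEM:coeff}, using the second bound for the term that contains $R^{-\ka}$. For almost every $s$,
\[
\big\|q\big(\tau_XA-b(X),z\big)\big\|_{-\ka,5\ka}\le CM\big(1+R^{-\ka}\jp X^\ka\big)\|z\|_{2\ka,2\ka}\le CM\jp X^{2\ka}\delta .
\]
Since $5\ka<1$, we can apply \eqref{EQ:smoothing} in \eqref{EQ:mild}:
\[
\|z(t)\|_{2\ka,5\ka}\le C\jp{X(t_0)}^{2\ka}\delta(t_0)+C\int_{t_0}^t(t-s)^{-13/20}M(s)\jp{X(s)}^{2\ka}\delta(s)\d s .
\]
For every $j\ge0$, the left-hand side is at least $2^{2\ka j}|D_jz(t,0)|=2^{2\ka j}|D_j\tilde w(t,x)|$. So the loss in the weight, from $2\ka$ to $5\ka$, has no effect. We divide by $\jp x^{2\ka}$, use \eqref{EQ:X} and take the supremum over $x$ and $j$. For $\zeta(t):=\delta(t)\exp(-c_0\int_{t_0}^tM\d r)$ the result is
\begin{equation}\label{EQ:volterra}
\zeta(t)\le C\zeta(t_0)+C\int_{t_0}^t(t-s)^{-13/20}M(s)\zeta(s)\d s .
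\end{equation}

\textit{Step $3$.} We conclude as in \cite{Fer24}. H\"older's inequality with exponents $4/3$ and $4$ turns \eqref{EQ:volterra} into
\[
\zeta(t)^4\le C\zeta(t_0)^4+C\int_{t_0}^tM^4\zeta^4\d s .
\]
Gr\"onwall's lemma and $M\ge1$ give
\[
\delta(t)\le C\delta(t_0)\exp\Big(C\int_{t_0}^tM^4\d s\Big)\qquad\text{whenever }0\le t-t_0\le1 .
\]
The interval $[4^Jt_1,4^Jt_2]$ can be split into at most $1+4^J(t_2-t_1)$ intervals of length at most one. We multiply the corresponding estimates and use $m\ge1$ to absorb the prefactors:
\[
\delta(4^Jt_2)\le C\delta(4^Jt_1)\exp\Big(c_*4^J\int_{t_1}^{t_2}m^4\d s\Big).
\]
Together with \eqref{EQ:scaling}, this proves \eqref{EQ:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH:main} \ref{IT:unique}]
Let $\eps(t):=\|w(t)\|_{2\ka,2\ka}/K\in[0,1]$. Suppose that $c_*\int_{t_1}^{t_2}m^4\d s\le\ka/16$. Since $2^J\le Ce^{\ka4^J/16}$, estimate \eqref{EQ:key} gives
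\[
\eps(t_2)\le Ce^{\ka4^J/8}\big(\eps(t_1)+e^{-\ka4^J}\big)\qquad\forall\,J\ge0 .
\]
If $\eps(t_1)=0$, we let $J\to\infty$ and find $\eps(t_2)=0$. Otherwise we take the least $J\ge0$ with $e^{-\ka4^J}\le\eps(t_1)$. Then either $J=0$ or $\ka4^J\le4\log(1/\eps(t_1))$. In all cases
\[
\eps(t_2)\le C_1\,\eps(t_1)^{1/2}
\]
with a universal $C_1\ge1$. We split $[0,T]$ into $N=\lceil16c_*\ka^{-1}\int_0^Tm^4\d s\rceil$ intervals of the above kind and iterate. This yields $\sup_{t\le T}\eps(t)\le C_1^2\,\eps(0)^{2^{-N}}$.
\end{proof}

\subsection{Infinite volume limit}

\begin{proof}[Proof of Theorem \ref{TH:main} \ref{IT:exist} and \ref{IT:limit}]
\textit{Step $1$.} We construct a measurable solution map. For $T\in(0,\infty]$, consider the set of pairs of continuous $E$-valued paths $(u,g)$ such that $u$ is a solution up to time $T$ with data $(u(0),g)$. This set is Borel, since \eqref{EQ:weak} only needs to be checked for countably many $t$ and $\varphi$. On it, the continuous map $(u,g)\mapsto(u(0),g)$ is injective by \ref{IT:unique}.

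By the Lusin-Souslin theorem, an injective Borel map from a Borel subset of a Polish space into a Polish space has Borel range and Borel inverse (\textit{cf.} \cite[Section 15.A]{Kec95}). Hence the set $\mathcal G_T$ of data that admit a solution is Borel, and the solution is a Borel function $\Phi_T$ on $\mathcal G_T$. By uniqueness,
\begin{equation}\label{EQ:adapted}
\Phi_\infty(u_0,g)|_{[0,T]}=\Phi_T(u_0,g|_{[0,T]})\qquad\forall\,(u_0,g)\in\mathcal G_\infty .
\end{equation}

\textit{Step $2$.} Let $(u,W)$ be the limit in law of a subsequence of $(v^n,W^n)$, as provided by Lemma \ref{LEM:apriori}. By Lemma \ref{LEM:gauss}, $u(0)$ has law $\mu$. The covariance of $W^n$ is a Riemann sum for the covariance of the noise in \eqref{EQ:NS}. Thus $W$ has the required law, and it is independent of $u(0)$. By lower semicontinuity, $u$ satisfies the first two bounds in \eqref{EQ:apriori}. Consequently, almost surely, $u(t)\in\cX$ for almost every $t$ and $\tn u\in L^8(0,T)$ for every $T$. Moreover
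\begin{equation}\label{EQ:Qconv}
\sup_{t\le T}\mE\|Q(u(t))-q(S_iu(t))\|_{-\ka,\ka}\le C2^{-\ka i/2}.
\end{equation}

Fix $t>0$ and $\varphi\in\cS$, and set
\[
\mathcal R_i(u,g):=\jp{u(t)-u(0)-\sqrt2g(t),\varphi}+\int_0^t\big\langle(\g-\Delta)u+\cP q(S_iu),\varphi\big\rangle\d s .
\]
The map $u\mapsto q(S_iu)$ is continuous from $E$ to $\cC^0_{4\ka}$, and $4\ka<1$. So $\mathcal R_i$ is continuous on $C([0,\infty);E)^2$ by \eqref{EQ:P}. For $n>i$, equation \eqref{EQ:vneq} gives
\[
\mathcal R_i(v^n,W^n)=\int_0^t\big\langle\cP[q(S_iv^n)-q(S_nv^n)]+(1-S_n)\cP q(S_nv^n)+r^n,\varphi\big\rangle\d s .
\]
By \eqref{EQ:apriori}, $\mE|\mathcal R_i(v^n,W^n)|\le C(2^{-\ka i/2}+2^{-n/2})$, and therefore $\mE|\mathcal R_i(u,W)|\le C2^{-\ka i/2}$. Letting $i\to\infty$ and using \eqref{EQ:Qconv}, we obtain \eqref{EQ:weak} almost surely for the given $t$ and $\varphi$. By continuity, it holds almost surely for all $t$ and $\varphi$ at once.

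\textit{Step $3$.} We have shown that almost surely $(u(0),W)\in\mathcal G_\infty$ and $u=\Phi_\infty(u(0),W)$. Fubini's theorem and \eqref{EQ:adapted} give \ref{IT:exist}. The law of $(u,W)$ does not depend on the subsequence, which gives \ref{IT:limit}.
\end{proof}

\begin{remark}
\begin{enumerate}[wide,label=$(\roman*)$]
\item By Lemma \ref{LEM:gauss}, any continuous process whose marginals equal $\mu$ has the integrability required in Definition \ref{DEF:sol}. Our uniqueness class thus contains the analogue on $\R^2$ of the class used in \cite{AF04}.
\item The sequence $L_n$ may diverge arbitrarily slowly. By a diagonal argument, one obtains the same limit by first taking a limit in law as $n\to\infty$ at fixed period, and then letting the period tend to infinity.
\end{enumerate}
\end{remark}

\section{Application to invariant measure}\label{SEC:measure}
In this section $u_0$ has law $\mu$ and is independent of $W$, and $u$ is the solution given by Theorem \ref{TH:main}. We study the process $U:=\Gamma(u)$. For $\g>0$ this is $u$ itself. For $\g=0$ it is the velocity relative to a particle carried by the mollified flow $S_0u$. Note that $U(0)=u_0$, because $\la(u_0)=0$ almost surely. For bounded Borel $F$ and $\mu$-almost every $x\in E$ we define
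\[
P_tF(x):=\mE\,F\big(\Gamma(\Phi_\infty(x,W))(t)\big),
\]
and we denote by $P_t^*$ the dual action on probability measures $\nu\ll\mu$.

\begin{theorem}\label{TH:ergo}
Let $\g\ge0$. Then
\begin{enumerate}[label=$(\roman*)$]
\item\label{IT:inv} $U$ is a stationary Markov process with marginal $\mu$ and transition operators $P_t$, which form a strongly continuous contraction semigroup on $L^2(\mu)$;
\item\label{IT:gap} $\|P_tF\|_{L^2(\mu)}\le e^{-\g t}\|F\|_{L^2(\mu)}$ for every $F\in L^2(\mu)$ with zero mean;
\item\label{IT:mix} $\mu$ is mixing, \textit{i.e.} $\int G\,P_tF\d\mu\to\int G\d\mu\int F\d\mu$ as $t\to\infty$, for all $F,G\in L^2(\mu)$;
\item\label{IT:ac} for every probability measure $\nu\ll\mu$ and every Borel set $A\subset E$ it holds $P_t^*\nu(A)\to\mu(A)$ as $t\to\infty$. In particular, $\mu$ is the only invariant probability measure in this class.
\end{enumerate}
\end{theorem}

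\subsection{Markov property}

\begin{proof}[Proof of Theorem \ref{TH:ergo} \ref{IT:inv}]
Since $\Gamma$ is continuous, $U^n=\Gamma(v^n)$ converges in law to $U$. By Lemmas \ref{LEM:gauss} and \ref{LEM:tracer}, $U$ is stationary with marginal $\mu$.

Let $\mathcal F_t$ be the completed $\sigma$-algebra generated by $u_0$ and $W|_{[0,t]}$, and let $Y$ be the tracer of $u$. Fix $t\geq0$. The vectors $y:=Y(t)$ and $c:=\dot Y(t)$ are $\mathcal F_t$-measurable, and $\g c=0$. We set
\[
\tilde u(s):=\tau_{y+sc}u(t+s)-c,\qquad\tilde W_s:=\int_0^s\tau_{y+rc}\d W_{t+r}.
\]
Translations are unitary on $L^2$ and commute with $\Pi$. Hence $\tilde W$ has the law of $W$ and is independent of $\mathcal F_t$. By \eqref{EQ:galileo}, $\tilde u$ is a global solution with data $(U(t),\tilde W)$, and so $\tilde u=\Phi_\infty(U(t),\tilde W)$ by uniqueness. The tracer of $\tilde u$ is $s\mapsto Y(t+s)-y-sc$, so that $\Gamma(\tilde u)=U(t+\cdot)$. Therefore
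\[
\mE\big[F(U(t+s))\,\big|\,\mathcal F_t\big]=P_sF(U(t)).
\]
The semigroup and contraction properties follow from this identity and from stationarity. Strong continuity holds on $C_b(E)$ because $U$ has continuous paths, and it extends to $L^2(\mu)$ by density.
\end{proof}

\subsection{Mixing}

\begin{proof}[Proof of Theorem \ref{TH:ergo} \ref{IT:gap}, \ref{IT:mix} and \ref{IT:ac}]
\textit{Step $1$.} We derive an energy identity in finite dimensions. Let $P^n_t$ be the semigroup of the diffusion $\check u^n$ in Lemma \ref{LEM:tracer}. Its generator is $\mathcal L_0+Z\cdot D$, where $\mathcal L_0$ is the Ornstein-Uhlenbeck operator, $D$ is the gradient on $H_n$ and $Z$ is conservative. Let $\cE_n(f):=\int|Df|^2\d\nu_n$.

For $F\in C_b(E)$ put $F_n(x):=F(x-\la(x))$, $x\in H_n$, and $f_t:=P^n_tF_n$. The function $f_t$ is bounded, and for $t>0$ it is a smooth solution of the Kolmogorov equation. If $\chi$ is a smooth radial cut-off on $H_n$, then $Z\cdot D\chi=0$, and thus
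\[
\frac{\mathrm d}{\mathrm dt}\int\chi f_t^2\d\nu_n=-2\int\chi|Df_t|^2\d\nu_n+\int f_t^2\,\mathcal L_0\chi\d\nu_n .
\]
We let $\chi\uparrow1$ by dilation. Then $\mathcal L_0\chi$ stays bounded and tends to zero pointwise, so
\begin{equation}\label{EQ:energy}
\Var_{\nu_n}(f_t)+2\int_s^t\cE_n(f_r)\d r=\Var_{\nu_n}(f_s)\qquad\forall\,0\le s\le t .
\end{equation}
Moreover, for $G\in C_b(E)$, the convergence of $U^n$ in law gives
\begin{equation}\label{EQ:cov}
\Cov_{\nu_n}(G_n,f_t)=\Cov\big(G(U^n(0)),F(U^n(t))\big)\longrightarrow\Cov_\mu(G,P_tF)\qquad\text{as }n\to\infty,
\end{equation}
and likewise $\Var_{\nu_n}(F_n)\to\Var_\mu(F)$.

\textit{Step $2$.} In a real Fourier basis of $H_n$, the measure $\nu_n$ is a product of Gaussians with variances $(\g+|k|^2)^{-1}$. The Gaussian Poincar\'e inequality gives $\g\Var_{\nu_n}(f)\le\cE_n(f)$. By \eqref{EQ:energy} and \eqref{EQ:cov},
\[
\Cov_\mu(G,P_tF)^2\le e^{-2\g t}\Var_\mu(G)\Var_\mu(F).
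\]
By density of $C_b(E)$ this proves \ref{IT:gap}, and also \ref{IT:mix} for $\g>0$.

\textit{Step $3$.} Let $\g=0$. Take $G(x)=\cos\jp{x,\varphi}$ or $G(x)=\sin\jp{x,\varphi}$, where $\varphi\in\cS$ and $\hat\varphi$ vanishes on $\{|k|<\eps\}$ for some $\eps>0$. Then $G_n$ depends only on the modes $|k|\ge\eps$. We apply the Poincar\'e inequality to the conditional expectation of $f_t$ given these modes, and find
\[
\Cov_{\nu_n}(G_n,f_t)^2\le\eps^{-2}\cE_n(f_t).
\]
By \eqref{EQ:energy}, \eqref{EQ:cov} and Fatou's lemma,
\[
\int_0^\infty\Cov_\mu(G,P_tF)^2\d t\le\frac{\Var_\mu(F)}{2\eps^2}.
\]
The function $t\mapsto\Cov_\mu(G,P_tF)$ is uniformly continuous by \ref{IT:inv}. Hence it tends to zero.

If $x\in E$ and $\la(x)=0$, then \eqref{EQ:low} shows that $(1-S_{-j})x-\la((1-S_{-j})x)\to x$ in $\cS'$ as $j\to\infty$. So the functionals $\jp{\cdot,\varphi}$ considered above generate the Borel $\sigma$-algebra up to $\mu$-null sets. Since they form a vector space, the corresponding functions $G$ span a dense subspace of $L^2(\mu)$. This proves \ref{IT:mix}.

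Finally, \ref{IT:ac} follows from \ref{IT:mix} with $F$ the indicator function of $A$, after approximating $\mathrm d\nu/\mathrm d\mu$ in $L^1(\mu)$ by bounded functions.
\end{proof}

\subsection{The fixed frame}
When $\g=0$, the velocities $u^n(0)$ are not tight, since $s_n\to\infty$. At each fixed time, however, the vorticity of $u^n$ converges in law to a white noise. One might therefore hope for a limit of the vorticity dynamics without any change of frame. The next result rules this out.

\begin{proposition}\label{PROP:sweep}
Let $\g=0$, let $\psi\in\cS$ be scalar and non-zero, and set $\omega_n(t):=\jp{\curl u^n(t),\psi}$. For every $t$, the variable $\omega_n(t)$ converges in law to a centered Gaussian of variance $\|\psi\|_{L^2}^2$, while
\[
\lim_{n\to\infty}\mE\Big|\int_0^t\omega_n(s)\d s\Big|=0 .
\]
In particular, no subsequence of $\omega_n$ converges in law in $C([0,T])$, for any $T>0$.
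\end{proposition}

\begin{proof}
The first assertion follows from stationarity, Lemma \ref{LEM:gauss} and \eqref{EQ:mu}. For the second, fix $N>0$ and let $h_n:=N/s_n\to0$. By stationarity,
\[
\mE\Big|\int_0^t\omega_n\d s\Big|\le t\,\mE|I_n|+Ch_n,\qquad I_n:=\frac1{h_n}\int_0^{h_n}\omega_n\d s,
\]
and $I_n$ is bounded in $L^2$. With $e_n:=V^n/s_n$, definition \eqref{EQ:vn} gives
\[
I_n=\frac1N\int_0^N\big\langle\curl v^n(r/s_n),\tau_{re_n}\psi\big\rangle\d r .
\]
The pair $(\curl v^n(0),e_n)$ is jointly Gaussian. For each test function $\psi'$, the covariance of $\jp{\curl v^n(0),\psi'}$ with $V^n$ is at most $CL_n^{-2}\sum_{k\in\Lambda_n,|k|\le2}|k|^{-1}$, which is bounded in $n$. So the pair converges in law to $(\omega,e)$, where $\omega$ is a white noise and $e$ is an independent standard Gaussian vector.

Since $v^n$ is tight in $C([0,\infty);E)$ and $s_n\to\infty$, the variable $I_n$ converges in law to $\jp{\omega,\psi_N}$, where $\psi_N:=N^{-1}\int_0^N\tau_{re}\psi\d r$. Hence $\limsup_n\mE|I_n|\le\mE\|\psi_N\|_{L^2}$. By Plancherel's identity and dominated convergence, the right-hand side tends to zero as $N\to\infty$.

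A continuous limit of $\omega_n$ would have vanishing integrals over all intervals, so it would be identically zero. This contradicts the first assertion.
\end{proof}

\appendix
\section*{Appendix}

\begin{proof}[\textbf{Proof of Lemma \ref{LEM:gauss}}]
Let $u$ have law $\nu_n$ and let $U:=u-\la(u)$. It is enough to consider $p>4/\ka$. All constants below are independent of $n$.

\textit{Step $1$.} The field $u$ is stationary in space, with
\[
\mE\,u(x)\otimes u(y)=\int e^{\mathrm ik\cdot(x-y)}\Pi(k)\,\sigma_n(\mathrm dk),\qquad\sigma_n:=\frac1{(2\pi L_n)^2}\sum_{k\in\Lambda_n}\frac{\delta_k}{\g+|k|^2}.
\]
Counting lattice points, we get for all $r>0$, $r'\ge1$ and $k_0\in\R^2$
\begin{equation}\label{EQ:count}
\sigma_n\big(r\le|k|\le4r\big)\le C,\qquad\sigma_n\big(|k|\ge r,\ |k-k_0|\le r'\big)\le C(r'/r)^2 .
\end{equation}
The measure $\sigma_n$ is invariant under the rotation $k\mapsto k^\perp$, and $\Pi(k)+\Pi(k^\perp)=I$. Hence
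\begin{equation}\label{EQ:iso}
\int f\,\Pi\d\sigma_n=\frac I2\int f\d\sigma_n\qquad\text{for every radial }f .
\end{equation}
For $\g=0$ this gives $s_n^2=\frac12\int\hat\rho^2\d\sigma_n$, which is comparable to $1+\log L_n$. This proves the last assertion of the lemma.

\textit{Step $2$.} We bound the linear quantities. By \eqref{EQ:count}, the Gaussian vectors $\Delta_jU(y)=\Delta_ju(y)$ have bounded variance, uniformly in $j\in\Z$ and $y$. So, for some small $c>0$, the variable
\[
\Xi:=\sum_{j\in\Z}2^{-|j|}\int_{\R^2}\jp y^{-3}e^{c|\Delta_jU(y)|^2}\d y
\]
satisfies $\mE\,\Xi\le C$. We apply \eqref{EQ:jensen} with $\Psi(r)=e^{cr^2}$, $N=3$ and $\max(j,0)$ in place of $j$:
\[
\exp\big(c|\Delta_jU(x)|^2/\|\rho\|_{L^1}^2\big)\le C8^{|j|}\jp x^3\,\Xi .
\]
Taking logarithms gives $[U]^2\le C(1+\log^+\Xi)$, so all moments of $[U]$ are bounded.

Next, $\mE|S_0U(x)|^2\le C(1+\log\jp x)$. For $\g>0$ this is clear. For $\g=0$ the left-hand side equals $\int\hat\rho(k)^2|e^{\mathrm ik\cdot x}-1|^2\sigma_n(\mathrm dk)$, and we sum \eqref{EQ:count} over dyadic shells. By \eqref{EQ:bernstein}, all moments of $\|S_0U\|_{\ka/2}$ are bounded. The same then holds for $\|U\|_{-\ka,\ka}$ and for $\|q(S_1U)\|_{-\ka,\ka}\le C\|S_1U\|_{\ka/2}^2$.

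\textit{Step $3$.} We bound $d_i(U)$. For $i\ge1$ we have $S_iS_0=S_0$, and thus
\[
q(S_{i+1}U)-q(S_iU)=2q(\Delta_{i+1}U,S_0U)+F_i,\qquad F_i:=q\big(\Delta_{i+1}u,(S_i+S_{i+1})(1-S_0)u\big).
\]
By Lemma \ref{LEM:besov}(a), the norm of the first term in $\cC^{-\ka}_\ka$ is at most
\[
C\|\Delta_{i+1}U\|_{-\ka,\ka/2}\|S_0U\|_{1,\ka/2}\le C2^{-\ka i/2}[U]\,\|S_0U\|_{\ka/2}.
\]
The field $F_i$ is stationary. Its mean vanishes by \eqref{EQ:iso}, because $q$ is trace-free. We have $D_jF_i=0$ for $j>i+4$. For $0\le j\le i+4$, Wick's formula gives
\begin{align*}
\mE|D_jF_i(x)|^2&\le C\,(\sigma_n\otimes\sigma_n)\big(2^i\le|k|\le2^{i+2},\ 1\le|k'|\le2^{i+2},\ |k+k'|\le2^{j+1}\big)\\
&\le C(1+i)4^{j-i}.
\end{align*}
Indeed, if $j\le i-2$, then $|k'|\ge2^{i-1}$, and we use the second bound of \eqref{EQ:count} for $k'$ and the first for $k$. If $j>i-2$, we drop the constraint on $k+k'$ and use the first bound on each dyadic shell.

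All $L^p$ norms are equivalent on the second Wiener chaos (\textit{cf.} \cite[Theorem 5.10]{Jan97}). So \eqref{EQ:bernstein} and $p>4/\ka$ yield
\[
\big(\mE\|F_i\|_{-\ka,\ka}^p\big)^{1/p}\le C\sum_{j=0}^{i+4}2^{(2/p-\ka)j}(1+i)^{1/2}2^{j-i}\le C2^{-\ka i/2}.
\]
This proves the second bound in \eqref{EQ:gauss}. The first follows by summing over $i$ and using Step $2$.

\textit{Step $4$.} By \eqref{EQ:gauss} and Lemma \ref{LEM:besov}(c), the measures $\mu_n$ are tight on $E$. The variance of $\jp{U,\varphi}$ is a Riemann sum for the integral in \eqref{EQ:mu}. The integrand is bounded, rapidly decreasing and continuous away from the origin, so these sums converge. Hence $\mu$ exists as a measure on $E$ and $\mu_n\to\mu$. The bounds \eqref{EQ:gauss} pass to $\mu$ by lower semicontinuity. In particular $\sum_id_i(U)<\infty$ for $\mu$-almost every $U$, and $\mu(\cX)=1$.
\end{proof}

\end{document}
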